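\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\CC}{\mathbb C}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\g}{\mathfrak g}
\newcommand{\h}{\mathfrak h}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fu}{\mathfrak u}
\newcommand{\U}{\mathrm U}
\newcommand{\Sy}{\mathrm S}
\newcommand{\Ze}{\mathrm Z}
\newcommand{\cD}{\mathcal D}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\Frac}{\operatorname{Frac}}
\newcommand{\la}{\langle}
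\newcommand{\ra}{\rangle}

\begin{document}

\title{The least central extension\\ in the Gelfand--Kirillov theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $\g$ be a complex simple Lie algebra with Weyl group $W$. Gelfand and
Kirillov proved that the skew field of fractions of $\U(\g)$ becomes a Weyl
skew field after an extension of its centre of degree $|W|$. By the theorems
of Premet and Gavrish, some extension is necessary unless $\g$ has type $A$.
We determine the least possible degree. It is $2^n$ for $B_n$ and $C_n$, it is
$2^{n-1}$ for $D_n$, and it is $6,\,96,\,72,\,576,\,17280$ for
$G_2,F_4,E_6,E_7,E_8$. The answer does not change if free canonical pairs are
adjoined. The lower bound comes from a relation between valuations compatible
with the Poisson bracket and special vertices of the Bruhat--Tits building.
\end{abstract}

\section{Main results}

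Let $\g$ be a complex semisimple Lie algebra with Cartan subalgebra $\h$,
root system $\Phi$ and Weyl group $W$. We identify $\g$ and $\h$ with their
duals by the Killing form $\la\ ,\ \ra$. The Harish-Chandra isomorphism
identifies the centre $\Ze(\g)$ of the enveloping algebra $\U(\g)$ with
$\CC[\h]^W$. Its field of fractions
$$
Z=\CC(\h)^W
$$
is the centre of the skew field $\Frac\U(\g)$. For any finite extension $L$ of
$Z$ put
$$
\U_L=L\otimes_{\Ze(\g)}\U(\g).
$$
This is a Noetherian domain, see Section 3. Its skew field of fractions
$D_L=L\otimes_Z\Frac\U(\g)$ has centre $L$.

Denote by $\mathrm A_r$ the complex Weyl algebra on $r$ canonical pairs. The
skew fields $\Frac(L\otimes\mathrm A_r)$ are the \emph{Weyl skew fields} over
$L$. We call $L$ a \emph{Weyl extension} of $Z$ if $D_L$ is isomorphic to one
of them as an $L$-algebra. We call $L$ a \emph{stably Weyl extension} if the
same is true of $\Frac(\U_L\otimes\mathrm A_m)$ for some $m\geqslant0$.

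The conjecture of Gelfand and Kirillov \cite{GK1} asserted that $Z$ itself is
a Weyl extension. For simple $\g$ this holds in type $A$ \cite{GK1} and fails
in all other types \cite{P,G}. On the other hand, $\CC(\h)$ is always a Weyl
extension \cite{GK2}. These results leave open how large an extension is
really needed. The aim of this article is to answer that question.

For a subgroup $\Gamma\subset W$ let $\Phi_\Gamma$ be the set of roots
vanishing on the fixed subspace $\h^\Gamma$. The Weyl group of $\Phi_\Gamma$
is the smallest parabolic subgroup of $W$ containing $\Gamma$. We say that
$\Gamma$ is \emph{of type $A$} if all irreducible components of $\Phi_\Gamma$
have type $A$. This property passes to subgroups. We say that $\Gamma$ is
\emph{elliptic} if $\h^\Gamma=0$.

\begin{theorem}\label{T1}
Let $\g$ be simple.

a) The least degree of a Weyl extension of $Z$ equals the least index of a
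parabolic subgroup of type $A$ in $W$. It is given by the table
$$
\begin{array}{c|c|c|c|c|c|c|c}
A_n&B_n,\,C_n\ (n\geqslant2)&D_n\ (n\geqslant4)&G_2&F_4&E_6&E_7&E_8\\ \hline
1&2^n&2^{n-1}&6&96&72&576&17280
\end{array}
$$

b) The greatest common divisor of the degrees of all Weyl extensions of $Z$
equals that of the indices of all parabolic subgroups of type $A$.

c) Both statements remain true for stably Weyl extensions.
\end{theorem}

The extensions in this theorem need not lie in $\CC(\h)$. For those which do,
we have more precise information.

\begin{theorem}\label{T2}
Let $\Gamma$ be a subgroup of $W$, and let $L=\CC(\h)^\Gamma$.

a) If $\Gamma$ is of type $A$, then $L$ is a Weyl extension.

b) If $L$ is a stably Weyl extension, then every Sylow subgroup of $\Gamma$ is
of type $A$.
\end{theorem}

For groups of prime power order this is a necessary and sufficient condition.
We do not decide what happens when all Sylow subgroups of $\Gamma$ are of type
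$A$ but $\Gamma$ is not. Theorem \ref{T1} does not depend on that case.

Both theorems are proved in Section 3. Their negative parts rest on a
statement about Poisson fields. Let $K\supset\CC$ be a field, and let $K'$ be
a Galois extension of $K$ whose Galois group is identified with a subgroup
$\Gamma\subset W$. We write the Galois action as a left superscript. Take
$\lambda\in\h\otimes K'$ such that
\begin{equation}\label{lambda}
{}^\sigma\lambda=\sigma^{-1}\lambda\ \text{ for all }\sigma\in\Gamma,
\qquad
\beta(\lambda)\neq0\ \text{ for all non-zero }\beta\in\ZZ\Phi.
\end{equation}
The main example is a finite extension $K$ of $\CC(\h)^W$, with $K'$ a
compositum of $K$ and $\CC(\h)$, and with $\lambda$ the generic point of $\h$.

The invariant polynomials on $\g$ take values in $K$ at $\lambda$. Prescribing
these values defines a $K$-variety $\cO\subset\g\otimes K$. Over $K'$ it
becomes the adjoint orbit of $\lambda$, so it is geometrically integral and
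symplectic. Let $E$ be the function field of $\cO\times\mathbb A^{2m}$, where
the second factor has the standard symplectic form. It is a Poisson field
over $K$.

We call $E$ \emph{polarized} if $E=B(t_1,\dots,t_n)$ for a subfield
$B\supset K$ and elements $t_i$ algebraically independent over $B$, such that
\begin{equation}\label{pol}
\{B,B\}=0,\qquad \{t_i,B\}\subset B,\qquad \{t_i,t_j\}\in B.
\end{equation}
The field $B$ is not required to be rational over $K$.

\begin{theorem}\label{T3}
If $E$ is polarized, then every Sylow subgroup of $\Gamma$ is of type $A$.
\end{theorem}

We prove this in Section 2. The generic point of $\cO$ determines a torsor
under a torus. The main step is Proposition \ref{key}, which shows that this
torsor is unramified at every discrete valuation whose ring is closed under
the Poisson bracket. A polarized field has enough such valuations to give a
contradiction.

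We close this section with some comments on earlier work. Premet \cite{P}
disproved the Gelfand--Kirillov conjecture outside the types $A$, $C$ and
$G_2$. He used reduction modulo primes and the non-rationality theorem of
Colliot-Th\'el\`ene, Kunyavski\u\i, Popov and Reichstein \cite{CKPR}. The
generic orbit and its torus are the main objects of \cite{CKPR}, and residues
of cohomology classes are a familiar tool in rationality problems. Rationality
alone cannot give Theorem \ref{T1}, since in type $C$ the generic orbit is
rational \cite{CKPR}. Gavrish \cite{G} disproved the conjecture in all types
other than $A$, together with its stable and Poisson versions, by means of an
anisotropic quadratic form. In our terms his theorem bounds the least degree
from below by $2$, and we know of no better earlier bound. Our passage from
skew fields to Poisson fields in Proposition \ref{symb}, by comparing two
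filtrations and using locally nilpotent derivations, is an adaptation of his
argument \cite[Sections 2.4 and 3]{G}. Theorem \ref{T2}(a) follows by standard
means from \cite{GK1,GK2} and the construction of Conze \cite{C}, and we claim
no novelty for it. What is new here is Theorem \ref{T3} and the sharp lower
bounds derived from it.

\section{Proof of Theorem \ref{T3}}

We begin with two lemmas on Weyl groups. Let $Q^\vee\subset P^\vee$ be the
coroot and coweight lattices, and let $\h_\QQ$ be their rational span. For
$y\in\h_\QQ$ let $W_y$ be the subgroup generated by the reflections in the
roots $\alpha$ with $\alpha(y)\in\ZZ$. Stabilizers of points in the affine
Weyl group are generated by reflections \cite[V.3.3]{B}. Hence
\begin{equation}\label{Wy}
W_y=\{\,w\in W:\ wy-y\in Q^\vee\,\}.
\end{equation}

\begin{lemma}\label{LA}
If $\Gamma$ is of type $A$, then the map
$H^1(\Gamma,Q^\vee)\to H^1(\Gamma,P^\vee)$ is zero.
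\end{lemma}

\begin{proof}
Any cocycle with values in $Q^\vee$ has the form $\sigma\mapsto\sigma y-y$
with $y\in\h_\QQ$. A basis of $\Phi_\Gamma$ extends to a basis of $\Phi$, so
the values of the cocycle lie in the coroot lattice of $\Phi_\Gamma$. Apply
(\ref{Wy}) to $\Phi_\Gamma$. We find that $\Gamma$ lies in the Weyl group of
the subsystem $\{\alpha\in\Phi_\Gamma:\alpha(y)\in\ZZ\}$. This subsystem
therefore has the same rank as $\Phi_\Gamma$. In type $A$ this forces it to be
the whole of $\Phi_\Gamma$. Choose $z\in P^\vee$ such that
$\alpha(z)=\alpha(y)$ for all $\alpha\in\Phi_\Gamma$. Then $\Gamma$ fixes
$y-z$, and our cocycle is $\sigma\mapsto\sigma z-z$.
\end{proof}

In the types $B_n,C_n,D_n$ the group $W$ permutes the vectors
$\pm\varepsilon_1,\dots,\pm\varepsilon_n$. Call an index $i$ \emph{negative}
for $\Gamma$ if some element of $\Gamma$ maps $\varepsilon_i$ to
$-\varepsilon_i$. Let $u=u(\Gamma)$ be the number of negative indices. Then
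$\Phi_\Gamma$ is the union of a system $B_u$, $C_u$ or $D_u$ respectively and
of components of type $A$. So $\Gamma$ is elliptic exactly when $u=n$. It is
of type $A$ exactly when $u\leqslant1$ in the types $B,C$, and exactly when
$u\leqslant3$ in type $D$.

\begin{lemma}\label{LB}
Let $\Gamma$ be an elliptic $p$-group which is not of type $A$, while all its
proper subgroups are. Then $\Gamma\subset W_y$ for some
$y\in\h_\QQ\setminus P^\vee$.
\end{lemma}

\begin{proof}
By projecting to a component of $\Phi$ not of type $A$, we may assume that
$\Phi$ is irreducible. Suppose that the lemma is false. By (\ref{Wy}),
\begin{equation}\label{false}
(\h_\QQ/Q^\vee)^\Gamma=P^\vee/Q^\vee.
\end{equation}
The left hand side has an element of order $p$, because $\Gamma$ is a
$p$-group. This excludes $G_2,F_4,E_8$. It also shows that $p=3$ for $E_6$,
and that $p=2$ in the other cases.

\emph{Type $E_7$.} The Weyl group of the subsystem $D_6+A_1$ has the form
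$W_y$ with $y\notin P^\vee$. Its index in $W$ is $63$. So it contains a
conjugate of $\Gamma$, contrary to (\ref{false}).

\emph{Type $E_6$.} Take a normal subgroup $\Gamma_0\subset\Gamma$ of index
$3$. It is of type $A$, so the lattice $Q^\vee\cap\h^{\Gamma_0}$ is not zero.
The group $\Gamma/\Gamma_0$ acts on it without non-zero fixed vectors. If its
rank is $2k$, then it contributes $3^k$ elements to the left hand side of
(\ref{false}). Hence $k=1$ and $\Phi_{\Gamma_0}$ has rank $4$. On each
component $A_j$ of this system, $\Gamma_0$ acts through a transitive subgroup
of $S_{j+1}$. So $j+1$ is a power of $3$, and $\Phi_{\Gamma_0}$ has type
$2A_2$. The roots orthogonal to it form a third system $A_2$. The $3$-group
$\Gamma$ preserves each of these three systems, and acts on it through its
Weyl group. But the Weyl group of $3A_2$ has the form $W_y$ with
$y\notin P^\vee$.

For the classical types, let $O$ be an orbit of $\Gamma$ on $\{1,\dots,n\}$
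with $|O|\geqslant2$. The stabilizers of the points of $O$ lie in a common
subgroup $\Gamma_0$ of index $2$. All points of $O$ are negative for
$\Gamma_0$. Hence all orbits have size $1$ in the types $B,C$, and size $1$ or
$2$ in type $D$. For each orbit $O$ define a character $\chi_O$ of $\Gamma$ by
$\chi_O(\sigma)=(-1)^k$, where $k$ is the number of sign changes made by
$\sigma$ on $O$. If $\chi_O$ is non-trivial on a normal subgroup of $\Gamma$,
then all points of $O$ are negative for that subgroup. We write $\chi_i$ for
$\chi_{\{i\}}$.

\emph{Type $C_n$ with $n\geqslant2$.} The element $y=\varepsilon_1/2$
contradicts (\ref{false}).

\emph{Type $B_n$ with $n\geqslant3$.} All $\chi_i$ are non-trivial, and
$u(\ker\chi_1)\leqslant1$. So $\chi_i=\chi_1$ for some $i\neq1$. The element
$y=(\varepsilon_1+\varepsilon_i)/2$ contradicts (\ref{false}).

\emph{Type $D_n$ with $n\geqslant4$.} There are at least two orbits. The
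product of the $\chi_O$ over a non-empty proper set of orbits is non-trivial.
Otherwise half the sum of the corresponding $\varepsilon_i$ would contradict
(\ref{false}). If all orbits have size $1$, it follows that
$\ker\chi_1\chi_2$ is a proper subgroup with $u=n$, which is impossible.

So there is an orbit $O$ of size $2$. Put $\Gamma_0=\ker\chi_O$, a subgroup of
index $2$. Every orbit $O'$ with $\chi_{O'}\neq\chi_O$ is negative for
$\Gamma_0$. If $\chi_{O'}=\chi_O$, then either $O'=O$ or these are the only
two orbits. In both cases $|O'|=2$. The group $\Gamma$ is transitive on the
four vectors $\pm\varepsilon_i$ with $i\in O'$, so it has an element acting on
them as $-1$. This element lies in $\Gamma_0$. Thus $u(\Gamma_0)=n$, which is
again impossible.
\end{proof}

Now suppose that $E$ is polarized, but some Sylow subgroup of $\Gamma$ is not
of type $A$. Choose in that Sylow subgroup a minimal subgroup not of type $A$,
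and replace $K$ by its fixed field. The field $E$ stays polarized under this
extension of constants. So we may assume that $\Gamma$ is a $p$-group not of
type $A$, and that all its proper subgroups are of type $A$.

Let us show that $\Gamma$ may also be assumed elliptic. Let $G$ be the adjoint
group of $\g$, and let $T$ be the torus with Lie algebra $\h$. Let $\fl$ be
the Levi subalgebra with root system $\Phi_\Gamma$. Write
$\g=\fn^-\oplus\fl\oplus\fn$, and let $N^-,G_\fl,N$ be the corresponding
subgroups. We have $\lambda=\lambda_0+\lambda_1$, where $\lambda_0$ is central
in $\fl$ and is defined over $K$, while $\lambda_1$ satisfies (\ref{lambda})
for $[\fl,\fl]$. Let $\cO_1$ be the variety attached to $\lambda_1$. Consider
the $K$-morphism
$$
N^-\times\fn\times\cO_1\to\cO,\qquad
(u,\nu,Y)\mapsto\Ad(u)(\lambda_0+Y+\nu).
$$
Over $K'$ this is the open embedding $N^-\times N\times G_\fl/T\to G/T$, where
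$g=unl$ corresponds to $\nu=\Ad(nl)\lambda-\Ad(l)\lambda$. Up to sign, the
symplectic form of $\cO$ pulls back to $d\la\lambda,g^{-1}dg\ra$ on $G$, and
$$
\la\lambda,g^{-1}dg\ra=\la\nu,u^{-1}du\ra+\la\lambda,l^{-1}dl\ra .
$$
The first summand is the Liouville form on the cotangent bundle of the affine
space $N^-$. So we can replace $\g$ by $[\fl,\fl]$ and $m$ by $m+\dim\fn$.

From now on $\Gamma$ satisfies the hypotheses of Lemma \ref{LB}. Fix an
element $y_0\notin P^\vee$ with $\Gamma\subset W_{y_0}$. Let $G_0\supset T$ be
the connected reductive subgroup of $G$ whose roots are those integral at
$y_0$. The $W_{y_0}$-invariant polynomials take values in $K$ at $\lambda$. So
the Kostant section \cite{K} for $G_0$ provides a point $X_0\in\cO(K)$ in the
Lie algebra of $G_0$. By Hilbert's Theorem 90 we have $X_0=\Ad(h_0)\lambda$
for some $h_0\in G_0(K')$.

Let $F\supset K$ be a field such that $F'=F\otimes_KK'$ is a field. Any point
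$X\in\cO(F)$ can be written as $\Ad(h)\lambda$ with $h\in G(F')$. By
(\ref{lambda}) the elements
$$
n_\sigma=h^{-1}\,{}^\sigma h\qquad\text{and}\qquad
n^0_\sigma=h_0^{-1}\,{}^\sigma h_0
$$
normalize $T$ and represent $\sigma\in W$. Hence
$$
c_\sigma=n_\sigma(n^0_\sigma)^{-1}\in T(F')=P^\vee\otimes F'^\times .
$$
This is a cocycle for the diagonal action of $\Gamma$. Its class
$$
\xi(X)\in H^1(\Gamma,P^\vee\otimes F'^\times)
$$
does not depend on $h$ and $h_0$, and it is compatible with extensions of $F$.

All valuations in this section are discrete, normalized and trivial on $K$. A
valuation $v$ of $F$ is unramified in $F'$. Choose an extension of $v$ to
$F'$, denote it by $v$ again, and let $\Gamma_v\subset\Gamma$ be its
stabilizer. Applying $v$ to cocycles gives the \emph{residue} map
$$
\partial_v:H^1(\Gamma,P^\vee\otimes F'^\times)\to H^1(\Gamma_v,P^\vee).
$$

Now let $X\in\cO(E)$ be the generic point, and put $\xi=\xi(X)$. For
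$a,b\in\g$ we have
\begin{equation}\label{moment}
\{\la X,a\ra,\la X,b\ra\}=\la X,[a,b]\ra .
\end{equation}

\begin{proposition}\label{key}
If the ring of a valuation $v$ of $E$ is closed under the Poisson bracket,
then $\partial_v\xi=0$.
\end{proposition}

\begin{proof}
By Hilbert's Theorem 90, the elements $h$ and $h_0$ can be chosen to come from
the simply connected cover of $G$. So $\partial_v\xi$ comes from
$H^1(\Gamma_v,Q^\vee)$. If $\Gamma_v\neq\Gamma$, then Lemma \ref{LA} applies.

Assume that $\Gamma_v=\Gamma$. Let $F$ be the completion of $E$, with
valuation ring $R$, uniformizer $\pi$ and residue field $\kappa$. The bracket
extends to $F$ by continuity, and $\{R,R\}\subset R$. The extension $F'/F$ is
unramified with Galois group $\Gamma$. Write $v(c_\sigma)=\sigma y-y$ with
$y\in\h_\QQ$. We have to prove that $y\in P^\vee$.

\medskip\noindent\emph{Step 1: a normal form for $X$.}
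For $\mu\in\h_\QQ$ and $r\in\QQ$ consider the Moy--Prasad lattice \cite{MP}
$$
\Lambda_{\mu,r}=\{\,a\in\g\otimes F:\ v(a_\alpha)+\alpha(\mu)\geqslant r
\ \text{ for all }\alpha\in\Phi\cup\{0\}\,\},
$$
where $a_\alpha$ is the component of $a$ of weight $\alpha$. We use the
following facts about the building of $G$ over $F'$, see
\cite[Sections 1--3]{T}. Its standard apartment is
$\h_\QQ\otimes\mathbb R$, and $t\in T(F')$ acts there as the translation by
$-v(t)$. Two points of this apartment are conjugate under $G(F')$ only if they
are conjugate under $W\ltimes P^\vee$. The lattice spanned by
$\Ad(g)\Lambda_{\mu,0}$ in $\g\otimes F'$ depends only on the point $g\mu$.
The Galois group fixes the standard apartment pointwise. Its set of fixed
points is the building over $F$ \cite[2.6.1]{T}, which is the union of the
translates of the standard apartment by $G(R)$.

We have $n_\sigma y=\sigma y-v(c_\sigma)=y$. So the point $hy$ of the building
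is fixed by the Galois group. Hence $hy=g\mu$ with $g\in G(R)$ and
$\mu\in Wy+P^\vee$. Since $\lambda\in\h\otimes K'$ lies in the lattice
attached to $y$, we obtain
$$
Y=\Ad(g^{-1})X\in\Lambda_{\mu,0}.
$$
It remains to prove that $\mu\in P^\vee$. We may assume that $\mu\neq0$.

Write $\Lambda_r=\Lambda_{\mu,r}$, and let $\Lambda_{r+}$ be the union of the
$\Lambda_s$ with $s>r$. We have $[\Lambda_r,\Lambda_s]\subset\Lambda_{r+s}$,
and the elements of $\la\Lambda_r,\Lambda_s\ra$ have valuation at least $r+s$.
Dividing $a_\alpha$ by $\pi^{r-\alpha(\mu)}$ identifies
$\Lambda_r/\Lambda_{r+}$ with the sum of the weight spaces of
$\g\otimes\kappa$ for which $\alpha(\mu)\in r+\ZZ$. These identifications
respect the Lie bracket. In particular $\fk=\Lambda_0/\Lambda_{0+}$ is a
reductive subalgebra of full rank in $\g\otimes\kappa$. Let $\fq\subset\fk$ be
the parabolic subalgebra defined by $\alpha(\mu)\leqslant0$, and let $\fu$ be
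its nilradical. Then $\fq$ is the image of the lattice
$$
I=\Lambda_0\cap(\g\otimes R).
$$

\medskip\noindent\emph{Step 2: the reduction of $Y$.}
Let $\bar Y\in\fk$ be the image of $Y$. Put
$$
f(z)=\prod_{\alpha\in\Phi}(z-\alpha(\lambda))\in K[z].
$$
The polynomial $zf(z)$ has simple roots and annihilates $\ad Y$. The operator
$\ad\bar Y$ on $\g\otimes\kappa$ is the graded operator associated with
$\ad Y$ on $\Lambda_0/\pi\Lambda_0$. So it is semisimple, with the same
characteristic polynomial as $\ad\lambda$. Hence the centralizer $\fc$ of
$\bar Y$ in $\g\otimes\kappa$ is a Cartan subalgebra, and $\fc\subset\fk$.

By (\ref{lambda}), evaluation at $\bar Y$ identifies the root lattice of $\fc$
with the group of all $\beta(\lambda)$, where $\beta\in\ZZ\Phi$. The Galois
group of the field $\kappa\otimes_KK'$ over $\kappa$ acts on this group
through $\Gamma$, which is elliptic. Therefore
\begin{equation}\label{aniso}
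\text{if $\nu\in\fc$ and all eigenvalues of $\ad\nu$ are rational, then }\nu=0.
\end{equation}
This has three consequences.
\begin{itemize}
\item[(i)] The algebra $\fk$ is semisimple. Indeed, its centre is spanned by
elements of $\h_\QQ$.
\item[(ii)] We have $\mu\notin\fc+\fu$. Indeed, all elements of $\mu+\fu$ have
the same adjoint eigenvalues as $\mu$.
\item[(iii)] The subalgebra $\fq$ and the element $\bar Y$ generate $\fk$.
Indeed, they generate a parabolic subalgebra of $\fk$, defined by
$\alpha(\nu)\leqslant0$ for some $\nu\in\h_\QQ$. Its semisimple element
$\bar Y$ is conjugate over $\kappa$ to an element commuting with $\nu$. So
$\nu=0$ by (\ref{aniso}).
\end{itemize}

\medskip\noindent\emph{Step 3: lifting.}
Consider the $\kappa$-vector space $V=\Lambda_{(-1)+}/\Lambda_0$. It has a
basis of elements $\pi^{\lfloor-\alpha(\mu)\rfloor}e_\alpha$, where $e_\alpha$
is a root vector and $\alpha(\mu)\notin\ZZ$. The Killing form induces a
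non-degenerate pairing $V\times V\to\pi^{-1}R/R$. Let $V^+\subset V$ be the
image of $\Lambda_{(-1)+}\cap(\g\otimes R)$. It is spanned by the basis
elements with $\alpha(\mu)<0$, so it is its own orthogonal. The operator
$\ad Y$ is invertible on $V$, because $\fc\subset\fk$.

The projection $e=f(\ad Y)/f(0)$ onto the centralizer of $Y$ preserves all the
lattices $\Lambda_r$. So does the polynomial $s$ in $\ad Y$ defined by
$(\ad Y)\,s=1-e$. If $r\notin\ZZ$, then $e\Lambda_r=e\Lambda_{r+}$. Hence
$$
e\Lambda_{(-1)+}=e\Lambda_0,\qquad e\Lambda_{0+}=\pi e\Lambda_0,\qquad
e\Lambda_0/\pi e\Lambda_0=\fc .
$$
On $\fk$ the operator $e$ induces the orthogonal projection onto $\fc$. This
projection maps $\fq$ onto $\fc$, since the orthogonal of $\fq$ in $\fk$ is
$\fu$, and $\fu\cap\fc=0$. By Nakayama's lemma $eI=e\Lambda_0$.

It follows that any element of $V^+$ has a representative
$b\in\Lambda_{(-1)+}\cap(\g\otimes R)$ with $eb=0$. Then $b=[Y,sb]$. Thus every
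element of $(\ad Y)^{-1}V^+$ has a representative $a$ such that
\begin{equation}\label{adm}
a\in\Lambda_{(-1)+}\qquad\text{and}\qquad[Y,a]\in\g\otimes R .
\end{equation}

By (ii), some element of $\fq$ is orthogonal to $\fc$ but not to $\mu$. Lift
it to $b_0\in I$. Then $eb_0\in\pi eI$, so we can choose the lift with
$eb_0=0$. The element $a_0=sb_0$ satisfies
\begin{equation}\label{a0}
a_0\in\Lambda_0,\qquad[Y,a_0]\in\g\otimes R,\qquad
\la\mu,[Y,a_0]\ra\in R^\times .
\end{equation}

\medskip\noindent\emph{Step 4: the Poisson bracket.}
Let $\Omega$ be the $R$-span of the differentials of elements of $R$ in the
module of K\"ahler differentials $\Omega_{F/K}$. The bracket defines an
$F$-bilinear form $\Pi$ on $\Omega_{F/K}$, and $\Pi(\Omega,\Omega)\subset R$.
For $a\in\g\otimes F$ put
$$
\omega_a=\la dX,\Ad(g)a\ra=\la dY,a\ra+\la g^{-1}dg,[Y,a]\ra .
$$
Here $g^{-1}dg\in\g\otimes\Omega$, because $g\in G(R)$. By (\ref{moment}),
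\begin{equation}\label{Pi}
\Pi(\omega_a,\omega_{a'})=\la Y,[a,a']\ra=\la[Y,a],a'\ra .
\end{equation}

Choose a basis of $\g$ consisting of vectors $e_j$ of weights $\alpha_j$. Then
$Y=\sum_j\pi^{m_j}r_je_j$ with $m_j=\lceil-\alpha_j(\mu)\rceil$ and
$r_j\in R$. So
$$
dY=\sum_j\pi^{m_j}e_j\,dr_j+Y'\,\frac{d\pi}{\pi},\qquad
Y'=\sum_jm_j\pi^{m_j}r_je_j\ \in\ -[\mu,Y]+\Lambda_{0+}.
$$
We have $\la\Lambda_0,\Lambda_{(-1)+}\ra\subset R$. Therefore for any $a$
satisfying (\ref{adm}),
$$
\omega_a\in\Omega+\la Y',a\ra\,\frac{d\pi}{\pi}\qquad\text{and}\qquad
\la Y',a\ra\in R .
$$
Modulo $\pi$ we have $\la Y',a_0\ra\equiv-\la\mu,[Y,a_0]\ra$, which is a unit
by (\ref{a0}). By subtracting from $a$ an $R$-multiple of $a_0$ we can make
$\la Y',a\ra=0$. This changes neither the conditions (\ref{adm}) nor the image
of $a$ in $V$.

Thus every element of $(\ad Y)^{-1}V^+$ has a representative $a$ with
$\omega_a\in\Omega$. By (\ref{Pi}), the subspaces $V^+$ and $(\ad Y)^{-1}V^+$
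are orthogonal. Hence they coincide, and $V^+$ is stable under $\ad Y$.
Passing to the associated graded space, we find that
$$
\fp=\bigoplus_{\alpha(\mu)<0,\ \alpha(\mu)\notin\ZZ}\kappa\,e_\alpha
$$
is stable under $\ad\bar Y$. It is also stable under $\fq$. By (iii) it is a
$\fk$-module. By (i) the trace of $\mu\in\fk$ on this module is zero. But all
eigenvalues of $\mu$ on $\fp$ are negative. So $\fp=0$, which means that
$\mu\in P^\vee$.
\end{proof}

The class $\xi$ does ramify at some valuations, as we now show.

\begin{lemma}\label{ram}
There are a finitely generated extension $F_1$ of $E$, in which $K$ is
algebraically closed, and a valuation $w$ of $F_1$ such that $\Gamma_w=\Gamma$
and $\partial_w\xi\neq0$. The ring of $w$ is a localization of a finitely
generated $K$-algebra.
\end{lemma}

\begin{proof}
Let $\pi$ be an indeterminate. Conjugation by $\pi^{y_0}$ is an automorphism
$\theta$ of $G_0$ defined over $K(\pi)$, since the roots of $G_0$ are integral
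at $y_0$. It is trivial on $T$. The point
$X_1=\theta(X_0)=\Ad(\theta(h_0))\lambda$ lies in $\cO(K(\pi))$. Its cocycle is
$$
\theta(n^0_\sigma)(n^0_\sigma)^{-1}=\pi^{\,y_0-\sigma y_0}.
$$
Put $F_1=K(G\times\mathbb A^{2m})(\pi)$, and let $w$ be the $\pi$-adic
valuation. Then $\Gamma_w=\Gamma$. If $g$ is the generic point of $G$, then
$\Ad(g)X_1$ is a generic point of $\cO$, and it has the same cocycle as $X_1$.
Together with the coordinates on $\mathbb A^{2m}$ it defines an embedding of
$E$ in $F_1$ over $K$. The residue $\partial_w\xi$ is the class of
$\sigma\mapsto y_0-\sigma y_0$. If it were zero, then $y_0-z$ would be fixed
by $\Gamma$ for some $z\in P^\vee$. This is impossible, since $\Gamma$ is
elliptic and $y_0\notin P^\vee$.
\end{proof}

We can now finish the proof of Theorem \ref{T3}. By (\ref{pol}) the ring
$B[t_1,\dots,t_n]$ is closed under the bracket. So are its localizations at
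prime ideals of height one. By Proposition \ref{key}, the residues of $\xi$ at
all the corresponding valuations $v$ vanish. Put $B'=B\otimes_KK'$. Unique
factorization in $B'[t_1,\dots,t_n]$ gives an exact sequence of
$\Gamma$-modules
$$
1\to B'^\times\to E'^\times\to\bigoplus_v\ZZ[\Gamma/\Gamma_v]\to0 .
$$
Tensor it with $P^\vee$ and use Shapiro's lemma. We see that $\xi$ is the
image of a class $\eta\in H^1(\Gamma,P^\vee\otimes B'^\times)$.

Take the valuation $w$ from Lemma \ref{ram}. Since $\partial_w\xi\neq0$, the
restriction of $w$ to $B$ is a positive multiple of a valuation $v$ with
$\Gamma_v=\Gamma$ and $\partial_v\eta\neq0$. Let $R_v$ be the ring of $v$, and
let $\varpi$ be a uniformizer. Each derivation $\{t_i,\,\cdot\,\}$ of $B$
extends to a $K$-derivation of $F_1$. By the last assertion of Lemma
\ref{ram}, its values on the ring of $w$ have valuations bounded from below.
So there is an integer $k\geqslant0$ such that
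$$
\varpi^k\{t_i,R_v\}\subset R_v\qquad\text{and}\qquad
\varpi^k\{t_i,t_j\}\in R_v
$$
for all $i,j$. Put $s_i=\varpi^{k+1}t_i$. Then $\{s_i,R_v\}\subset R_v$ and
$$
\{s_i,s_j\}=\varpi^{2k+2}\{t_i,t_j\}
+(k+1)\,\varpi^k\bigl(\{t_i,\varpi\}\,s_j-\{t_j,\varpi\}\,s_i\bigr).
$$
Thus $R_v[s_1,\dots,s_n]$ is closed under the bracket. Its localization at the
ideal generated by $\varpi$ is the ring of a valuation $\tilde v$ of $E$
extending $v$. The residue field of $\tilde v$ is purely transcendental over
that of $v$. Hence $\Gamma_{\tilde v}=\Gamma$ and
$\partial_{\tilde v}\xi=\partial_v\eta\neq0$. This contradicts Proposition
\ref{key}, and Theorem \ref{T3} is proved.

\section{Proofs of Theorems \ref{T1} and \ref{T2}}

Let $L$ be a finite extension of $Z$. The standard filtration of $\U(\g)$
defines a degree function on $Z$. It is the negative of a discrete valuation,
and it agrees with the usual degree of rational functions on $\h$. Fix an
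extension of this degree function to $L$, with ramification index $e$ and
residue degree $f$. The associated graded ring $\gr L$ is a domain, free of
rank $ef$ over $\gr Z$. So
$$
K=\Frac(\gr L)
$$
is an extension of $\Frac(\gr Z)=\CC(\h)^W$ of degree $ef$. The extension
$L/Z$ is separable and the valuation is discrete. Therefore, if
$K_1,\dots,K_s$ are the fields obtained from all extensions of the degree
function, then
\begin{equation}\label{sum}
[L:Z]=\sum_{i=1}^s\,[K_i:\CC(\h)^W].
\end{equation}
Let $\cO$ and $E$ be attached to $K$ and to the generic point of $\h$, as in
Section 1.

Put $A=\U_L\otimes\mathrm A_m$. By Kostant's theorem \cite{K}, the symmetric
algebra $\Sy(\g)$ has a homogeneous basis over $\Sy(\g)^\g$. Its lift is a
basis of $\U(\g)$ over $\Ze(\g)$. Filter $\mathrm A_m$ by the order of
differential operators, and take its monomial basis. The products $u_j$ of
these basis elements form a basis of $A$ over $L$. For $l_j\in L$ put
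$$
\deg\sum_jl_ju_j=\max_j\,(\deg l_j+\deg u_j).
$$
This defines a filtration of the algebra $A$, and
$$
\gr A=\bigl(\gr L\otimes_{\Sy(\g)^\g}\Sy(\g)\bigr)\otimes\gr\mathrm A_m
\subset K[\cO\times\mathbb A^{2m}].
$$
So $\gr A$ is a domain with field of fractions $E$. Hence $A$ is a domain. It
is Noetherian, being a quotient of $\U(\g\otimes L)\otimes\mathrm A_m$.

The degree and the leading symbol $\sigma$ extend from $A$ to $\Frac A$ in the
usual way, see \cite[Section 2.1]{G}. The map
$\sigma:(\Frac A)^\times\to E^\times$ is multiplicative. For non-zero $a,b$ we
have
\begin{equation}\label{br}
\deg\,[a,b]\leqslant\deg a+\deg b-1 .
\end{equation}
The bracket $\{\sigma a,\sigma b\}$ equals $\sigma[a,b]$ if (\ref{br}) is an
equality, and it is zero otherwise. The next proposition follows the method of
\cite{G}. We give the proof, since our algebra $A$ is more general than the
one considered there.

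\begin{proposition}\label{symb}
If $\Frac A$ is a Weyl skew field over $L$, then $E$ is polarized.
\end{proposition}

\begin{proof}
Let $x_1,\dots,x_r$ and $\partial_1,\dots,\partial_r$ be Weyl generators of
$\Frac A$ over $L$. Put $M=L(x_1,\dots,x_r)$. Let
$\cR=M[\partial_1,\dots,\partial_r]$ be the ring of differential operators of
$M$. The operators of order at most $d$ form a left $M$-vector space $\cR_d$
of dimension $\binom{d+r}{r}$. Let $2n$ be the transcendence degree of $E$
over $K$.

First we show that $r\leqslant n$. The principal symbol of differential
operators extends to a multiplicative map from $(\Frac A)^\times$ to a field
of transcendence degree $2r$ over $L$. The images of the non-zero elements of
$A$ generate that field. Choose $2r$ elements of $A$ whose principal symbols
are algebraically independent over $L$. The ordered monomials in these
elements are linearly independent over $L$. Now filter the $L$-algebra $A$ by
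the length of words in $\g$ and in the generators of $\mathrm A_m$. The
associated graded algebra is a quotient of the coordinate ring of the product
of the nilpotent cone with $\mathbb A^{2m}$. This variety has dimension $2n$.
Comparing growth, we get $2r\leqslant2n$.

Let $B_0\subset E$ be the field generated by $\sigma(M^\times)$. It contains
$K$, and $\{B_0,B_0\}=0$. Let $C\subset E$ be the ring generated by the
symbols of the non-zero elements of $\cR$. Its field of fractions is $E$. If
some elements of $\cR$ have symbols algebraically independent over $B_0$, then
the ordered monomials in them are left linearly independent over $M$. By the
growth of $\cR_d$, there are at most $r$ such elements. So $B_0$ has
transcendence degree at least $2n-r\geqslant n$ over $K$.

Choose $c_1,\dots,c_n\in M^\times$ whose symbols are algebraically independent
over $K$. The derivations $H_i=\{\sigma c_i,\,\cdot\,\}$ commute. They are
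linearly independent over $E$, since the bracket is non-degenerate. Their
common kernel $B$ is therefore algebraic over
$K(\sigma c_1,\dots,\sigma c_n)$, and so $\{B,B\}=0$. We have
$[c_i,\cR_d]\subset\cR_{d-1}$. Hence each $H_i$ preserves $C$ and is locally
nilpotent on it. The same holds for the ring $BC$.

Consider those $t\in BC$ for which all $H_it$ lie in $B$. The vectors
$(H_1t,\dots,H_nt)$ form a subspace of $B^n$. After a linear change of the
$H_i$ over $B$, it is spanned by the first $j$ basis vectors. Let
$t_1,\dots,t_j$ correspond to these vectors. By Taylor's formula, $BC$ is the
polynomial ring in $t_1,\dots,t_j$ over the common kernel $C_1$ of
$H_1,\dots,H_j$ in $BC$. If $C_1\neq B$, then local nilpotence gives an
element $t\in C_1\setminus B$ with all $H_it\in B$. This contradicts the
choice of $j$. So $BC=B[t_1,\dots,t_j]$, and $j=n$ by counting transcendence
degrees.

Return to the original $H_i$, and choose the generators $t_j$ so that
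$H_it_j=\delta_{ij}$. By the Jacobi identity, every $H_k$ annihilates
$\{t_i,t_j\}$ and $\{t_i,B\}$. This proves (\ref{pol}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
For $L=\CC(\h)^\Gamma$ take the usual degree of rational functions. Then
$K=\CC(\h)^\Gamma$, and Part (b) follows from Proposition \ref{symb} and
Theorem \ref{T3}.

A finite extension of a Weyl extension is again one. So in Part (a) we may
assume that $\Gamma$ is the Weyl group of a Levi subalgebra $\fl$ whose simple
ideals have type $A$. Let $N^-,G_\fl,N$ be as in Section 2. The algebra
$\U(\g)$ acts on the open subset $N^-\times G_\fl$ of $G/N$ by differential
operators commuting with the right action of $G_\fl$. This gives the
homomorphism of Conze \cite{C},
$$
\psi_{\g,\fl}:\U(\g)\to\cD(N^-)\otimes\U(\fl).
$$
Here $\cD(N^-)$ is the algebra of differential operators on the affine space
$N^-$, so it is a Weyl algebra. For compatible Borel subalgebras of $\g$ and
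$\fl$ we have
\begin{equation}\label{trans}
\psi_{\g,\h}=(1\otimes\psi_{\fl,\h})\circ\psi_{\g,\fl}.
\end{equation}
After an affine change of coordinates on $\h$, the map $\psi_{\g,\h}$
restricts to the Harish-Chandra isomorphism $\Ze(\g)\to\CC[\h]^W$, while
$\psi_{\fl,\h}$ maps $\Ze(\fl)$ isomorphically onto $\CC[\h]^\Gamma$.

Let us check that $\psi_{\g,\h}$ identifies $D_{\CC(\h)}$ with the skew field
of fractions of its target. This is the theorem of \cite{GK2} in the form that
we need. The generic weight $\lambda$ is not integral on any coroot. By
\cite{BB}, the algebra $\U_{\CC(\h)}$ is the algebra of global sections of the
sheaf $\cD_\lambda$ of twisted differential operators on the flag variety.
Moreover, every quasi-coherent module over $\cD_\lambda$, or over its twist by
a line bundle, is generated by global sections. So for any line bundle
$\mathcal L$ the sheaf $\mathcal L^{-1}\otimes\cD_\lambda$ has a non-zero
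section $P$. For non-zero sections $s,s'$ of $\mathcal L$ we get
$s/s'=(sP)(s'P)^{-1}$. Thus $D_{\CC(\h)}$ contains all rational functions on
the flag variety. It also contains a frame of vector fields on the big cell,
and our claim follows.

The same claim holds for $\fl$, and in particular $\psi_{\fl,\h}$ is
injective. By (\ref{trans}), the map $\psi_{\g,\fl}$ induces an embedding of
$L$-algebras
$$
D_L\subset\Frac\bigl(\cD(N^-)\otimes\U(\fl)\bigr)
$$
which becomes an equality after tensoring with $\CC(\h)$ over $L$. So it is an
equality. By \cite{GK1}, the skew field $\Frac\U(\fl)$ is a Weyl skew field
over its centre $L$. This proves Part (a).
\end{proof}

To obtain the numbers in Theorem \ref{T1}, we need one more lemma.

\begin{lemma}\label{orders}
Let $\g$ be simple, and let all Sylow subgroups of $\Gamma\subset W$ be of
type $A$. Then $|\Gamma|$ divides the least common multiple of the orders of
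the parabolic subgroups of type $A$, and does not exceed the largest of these
orders.
\end{lemma}

\begin{proof}
The first assertion is clear, and in type $A_n$ so is the second. In the other
types, a maximal subdiagram of type $A$ is obtained from the Dynkin diagram by
deleting an end of the multiple edge, or the branch vertex, or one of its
neighbours. The resulting parabolic subgroups have the following orders, the
largest being listed first.
$$
\begin{array}{c|c|l}
&|W|&\text{orders}\\ \hline
B_n,\,C_n&2^n\,n!&n!,\ \ 2\,(n-1)!\\
D_n&2^{n-1}\,n!&n!,\ \ 4\,(n-2)!,\ \ 24\,(n-3)!\\
G_2&12&2\\
F_4&1152&12\\
E_6&51840&720,\ \ 240,\ \ 72\\
E_7&2903040&5040,\ \ 1440,\ \ 720,\ \ 288\\
E_8&696729600&40320,\ \ 10080,\ \ 2880,\ \ 1440
\end{array}
$$
For $G_2,F_4,E_6,E_8$ the largest order is the least common multiple.

For $E_7$ the least common multiple is $10080$. Suppose that $\Gamma$ has this
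order. The element $-1$ generates an elliptic $2$-group, so it does not lie in
$\Gamma$. Hence $\Gamma$ embeds in $W/\{\pm1\}\cong\mathrm{Sp}_6(2)$. The only
maximal subgroups of this group with order divisible by $35$ are isomorphic to
$S_8$ \cite{At}. But $S_8$ has no subgroup of index $4$. So
$|\Gamma|\leqslant5040$.

In the classical types let $\Delta\subset\Gamma$ be the subgroup of sign
changes. If $\Delta$ is trivial, then $|\Gamma|\leqslant n!$. Otherwise put
$u=u(\Delta)$. The group $\Delta$ is a normal $2$-subgroup of $\Gamma$. So it
is of type $A$, and $\Gamma$ preserves the set of its negative indices. In the
types $B_n,C_n$ we get $u=1$ and $|\Gamma|\leqslant2\,(n-1)!\leqslant n!$. In
type $D_n$ we get $u=2$ or $u=3$, and
$|\Gamma|\leqslant2^{u-1}\,u!\,(n-u)!\leqslant n!$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
Let $L$ be a stably Weyl extension. Take the fields $K_i$ from (\ref{sum}).
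Let $\Gamma_i\subset W$ be the Galois group over $K_i$ of a compositum of
$K_i$ and $\CC(\h)$. Then $K_i$ contains $\CC(\h)^{\Gamma_i}$, so
$[K_i:\CC(\h)^W]$ is a positive multiple of $[W:\Gamma_i]$. By Proposition
\ref{symb} and Theorem \ref{T3}, all Sylow subgroups of $\Gamma_i$ are of type
$A$. By Lemma \ref{orders} and (\ref{sum}), the degree $[L:Z]$ is at least the
least index of a parabolic subgroup of type $A$. It is also divisible by the
greatest common divisor of these indices. Conversely, by Theorem \ref{T2}(a)
each of these indices is the degree of a Weyl extension. The values in Part
(a) are read from the table in the proof of Lemma \ref{orders}.
\end{proof}

\end{document}
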